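\documentclass{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Blowup for Schr\"odinger maps]{Blowup for Schr\"odinger maps into the hyperbolic plane in dimensions five and higher}
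\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Schr\"odinger maps from $\R^d$, or from a flat $d$-torus, into the hyperbolic plane can blow up in finite time from smooth data of finite energy, for every $d\ge5$. The same follows for maps into any closed hyperbolic surface. The proof carries front compression, a mechanism developed for defocusing Schr\"odinger and wave equations, over to this geometric flow. It rests on a gauge in which the flow is a symmetric hyperbolic system with a skew-adjoint dispersive term.

The hyperbolic part has a countable family of smooth radial imploding profiles. For the first of them, dispersion is never negligible. Following an idea of Buckmaster and Chen \cite{BC}, we work with members of high order. They reach every dimension that the radial mechanism allows, and they give infinitely many blowup rates.
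\end{abstract}

\maketitle

\section{Introduction}

We study the formation of singularities for Schr\"odinger maps into the hyperbolic plane:
\begin{equation}\label{eq:SM}
\pa_tu=J\sum_{k=1}^d\nabla_k\pa_ku,\qquad u:[0,T)\times M\to\HH^2 .
\end{equation}
Here $M$ is $\R^d$ or a flat $d$-torus, $\nabla_k$ is the covariant derivative along $u$, and $J$ is the complex structure. We realize $\HH^2$ as the upper sheet of the unit hyperboloid in $\R^{1,2}$. The equation makes sense for any K\"ahler target, and for the sphere it is the Landau--Lifshitz equation of ferromagnetism. Smooth localized data launch a unique smooth solution for a short time \cite{SSB,DW,McG}. The flow conserves the energy
\[
E(u)=\frac12\int_M|\nabla u|^2\,dx .
\]
On $\R^d$, the symmetry $u(t,x)\mapsto u(\lambda^2t,\lambda x)$ multiplies $E$ by $\lambda^{2-d}$. The problem is therefore subcritical for $d=1$, critical for $d=2$, and supercritical for $d\ge3$.

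Small data in the critical Sobolev space give global solutions \cite{BIKT1,Li}. The question of blowup for large data was raised in W.~Ding's ICM address \cite{Ding}. For $d=2$ and the sphere as target, it was answered by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Perelman \cite{Per}, whose solutions concentrate a harmonic map. The hyperbolic plane admits no such bubble, and it plays the role of the defocusing target. Indeed, equivariant maps from $\R^2$ to $\HH^2$ are global for large data \cite{BIKT2}. The self-similar solutions in \cite{DTZ,GSZ} and the explicit singular solutions with hyperbolic target in \cite{QDing} have infinite energy. We are not aware of an earlier example of blowup from smooth finite energy data for a negatively curved target in any dimension, or on $\R^d$ with $d\ge3$ for any complete target.

For power nonlinearities, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} discovered that defocusing Schr\"odinger equations can blow up by front compression. The phase of the solution diverges, dispersion becomes a lower order effect, and the dynamics is governed by an imploding fluid. Shao, Wei and Zhang \cite{SWZ1,SWZ2} found the same mechanism in the complex wave equation. The mechanism requires an inequality for the self-similar exponent. Buckmaster and Chen \cite{BC} saturated this inequality in four dimensions by leaving the first smooth profile and constructing profiles of high order, which accumulate at a degenerate limit of the sonic point. We apply this strategy to \eqref{eq:SM}.

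\subsection{Self-similar ansatz}

Let $e_1$ and $e_2=Je_1$ be an orthonormal frame along $u$, and let $\bF=(u,e_1,e_2)\in SO^+(1,2)$. Then
\begin{equation}\label{eq:frame}
d\bF=\bF\,\Theta,\qquad
\Theta=\begin{pmatrix}0&\theta^1&\theta^2\\ \theta^1&0&-\cA\\ \theta^2&\cA&0\end{pmatrix},
\end{equation}
for real one-forms $\theta^1,\theta^2,\cA$ on spacetime. With $\theta=\theta^1+i\theta^2$, the integrability conditions for \eqref{eq:frame} are
\begin{equation}\label{eq:struct}
d\theta+i\cA\wedge\theta=0,\qquad d\cA=\theta^1\wedge\theta^2 .
\end{equation}
We sum over repeated spatial indices. Let $a\in\C^d$ and $w\in\R^d$ be the spatial components of $\theta$ and $\cA$, and let $D_k=\pa_k+iw_k$. Equation \eqref{eq:SM} says that the time component of $\theta$ is $iD_ka_k$. We fix the gauge by prescribing the time component of $\cA$:
\begin{equation}\label{eq:forms}
\theta=b\,dt+a_k\,dx^k,\qquad b=iD_ka_k,\qquad \cA=-|w|^2dt+w_k\,dx^k .
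\end{equation}
Note that $|\nabla u|=|a|$. As shown in Appendix \ref{app:gauge}, \eqref{eq:struct} then amounts to the evolution system
\begin{equation}\label{eq:sys}
\begin{aligned}
\pa_ta+2w\cdot\nabla a+B(a,w)&=i\Delta a,\\
\pa_tw+2w\cdot\nabla w+\Re B(\bar a,a)&=0,
\end{aligned}
\qquad B(p,q)_k=p_k\pa_lq_l+p_l\pa_kq_l-p_l\pa_lq_k ,
\end{equation}
together with the constraints
\begin{equation}\label{eq:constr}
X_{kl}:=D_ka_l-D_la_k=0,\qquad Y_{kl}:=\pa_kw_l-\pa_lw_k-\Im(\bar a_ka_l)=0 .
\end{equation}

We call $(a,w)$ \emph{radial} if $a=\alpha(t,|x|)\,x$ and $w=\omega(t,|x|)\,x$. Radial fields satisfy \eqref{eq:constr} identically. With $r=|x|$ and $\Lambda=r\pa_r$, the system \eqref{eq:sys} reduces for them to
\begin{equation}\label{eq:rad}
\begin{aligned}
\pa_t\alpha+2\omega(\Lambda+1)\alpha+\alpha(\Lambda+d)\omega&=i\cL\alpha,\\
\pa_t\omega+2\omega(\Lambda+1)\omega+\Re\big(\bar\alpha(\Lambda+d)\alpha\big)&=0,
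\end{aligned}
\qquad \cL=r^{-2}\Lambda(\Lambda+d).
\end{equation}

Equation \eqref{eq:SM} is invariant under time reversal combined with a reflection of $\HH^2$. We may thus put the singularity at $t=0$ and work in $t>0$. Consider the ansatz
\begin{equation}\label{eq:ansatz}
\alpha=t^{-1}P(\xi),\qquad \omega=t^{-1}W(\xi),\qquad \xi=r/t^\beta,
\end{equation}
with $P,W$ real. The left sides of \eqref{eq:rad} scale like $t^{-2}$, and $\cL\alpha$ scales like $t^{-1-2\beta}$. Dispersion is of lower order exactly when
\begin{equation}\label{eq:delta}
\delta:=1-2\beta>0 .
\end{equation}
This is the front compression regime: $w$ is the gradient of a phase of size $t^{-\delta}$. The energy in the ball $r\le t^\beta$ has size $t^{(d+2)\beta-2}$, so we also need $\beta\ge\frac2{d+2}$.

If $\cL\alpha$ is dropped, the density $n=r^2\alpha^2$ and the velocity $v=2r\omega$ solve
\[
\pa_tn+r^{1-d}\pa_r(r^{d-1}nv)=0,\qquad \pa_tv+v\pa_rv+\pa_rn=-\frac{2(d-1)}{r}\,n .
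\]
These are the radial Euler equations with adiabatic exponent $2$ and an additional force directed at the origin.

\subsection{Main results}

The smooth profiles occur at the exponents
\begin{equation}\label{eq:beta}
\beta_j=\frac3{d+2}+\frac1{2j},\qquad j=1,2,\dots
\end{equation}
Condition \eqref{eq:delta} holds for $\beta_j$ if and only if $d\ge5$ and $j>\frac{d+2}{d-4}$. For $t\ge0$ and $(t,x)\ne(0,0)$, let $\varrho_j(t,x)$ be the unique positive root of
\begin{equation}\label{eq:rho}
\frac t\varrho+\frac{|x|^{2j}}{\varrho^{2j\beta_j}}=1 .
\end{equation}
It is comparable to $t+|x|^{1/\beta_j}$. We write $H^\infty=\bigcap_sH^s(M)$.

\begin{thm}\label{thm:main}
Let $d\ge5$, and let $M$ be $\R^d$ or a flat $d$-torus. Let $x_1,\dots,x_m$ be distinct points of $M$, and let $j_1,\dots,j_m$ be integers larger than $\frac{d+2}{d-4}$. There exist $T,\varepsilon,C>0$, a point $Q\in\HH^2$, and a solution $u$ of \eqref{eq:SM} with
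\[
u-Q\in C^\infty([0,T);H^\infty)
\]
and the following properties.
\begin{enumerate}
\item The map $u$ extends smoothly to $[0,T]\times M$ with the points $(T,x_i)$ removed.
\item Fix $i$, and let $\beta=\beta_{j_i}$ and $\varrho=\varrho_{j_i}(T-t,x-x_i)$. For $|x-x_i|\le\varepsilon$,
\begin{equation}\label{eq:asym}
\Big|\,|\nabla u(t,x)|-\frac{|x-x_i|}{(d+2)\varrho}\,\Big|\le C\varrho^{-1/2}.
\end{equation}
In particular, as $t\to T$ and as $x\to x_i$ respectively,
\begin{equation}\label{eq:rate}
\sup_{|x-x_i|\le\varepsilon}|\nabla u(t,x)|\asymp(T-t)^{\beta-1},\qquad
|\nabla u(T,x)|=\frac{1+o(1)}{d+2}\,|x-x_i|^{1-1/\beta}.
\end{equation}
\end{enumerate}
\end{thm}

Since $\beta<\frac12$, each rate in \eqref{eq:rate} is faster than the rate $(T-t)^{-1/2}$ suggested by scaling. The theorem also covers compact targets.

\begin{cor}\label{cor:targets}
Let $d\ge5$ and $M$ be as above. Let $\Sigma$ be a K\"ahler manifold that receives a nonconstant, holomorphic, totally geodesic map from $\HH^2$. For example, $\Sigma$ may be a closed oriented hyperbolic surface, or a quotient of a Hermitian symmetric space of noncompact type. Then some smooth null-homotopic map $M\to\Sigma$ of finite energy evolves into a Schr\"odinger map whose gradient becomes unbounded in finite time. For $M=\R^d$, the energy can be any positive number.
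\end{cor}

The harmonic map heat flow between closed manifolds is globally regular when the target has nonpositive curvature \cite{ES}. Corollary \ref{cor:targets} shows that this fails for the Schr\"odinger flow, already for maps from a flat $5$-torus to a surface of genus two.

\begin{remark}
The first profile, $j=1$, violates \eqref{eq:delta} in every dimension. For $d=5$ we need $j\ge8$. By Proposition \ref{prop:profile}, no nonconstant smooth profile of the form \eqref{eq:ansatz} has $\frac2{d+2}\le\beta<\frac12$ when $d\le4$. Thus Theorem \ref{thm:main} covers every dimension accessible to this ansatz. We do not decide whether blowup occurs for $d=3,4$ or for the sphere, and we make no claim of stability.
\end{remark}

\subsection{Comparison with earlier methods}

From \cite{BC} we take the central idea. The exponent $\kappa$ of the profile equation at its singular point is sent to infinity, so that the self-similar exponent approaches its limiting value and front compression applies in the largest possible range. In \cite{BC}, smoothness of the profile is obtained from estimates of Taylor coefficients and a shooting argument, with computer assistance. In our problem the sound speed vanishes at the origin, and the degenerate limit is the one in which the origin becomes sonic. Smoothness then forces one Riemann invariant to vanish, and the remaining equation can be integrated. The proof needs no computer.

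To pass from a profile to a solution, we build an approximate solution with a rapidly vanishing error, and we solve for the remainder starting from the singular time. This scheme goes back to Merle \cite{Merle}, and it was combined with front compression in \cite{SWZ2}.

The scheme needs an energy estimate that loses only a power of $t$. A direct estimate for \eqref{eq:SM} involves the curvature term $|\nabla u|^2\asymp t^{-1-\delta}$, and so loses a factor $\exp(Ct^{-\delta})$. The gauge \eqref{eq:forms} removes this loss. Moving frames for Schr\"odinger maps are standard \cite{CSU}, and the use of a complex amplitude together with a phase that absorbs the nonlinearity is due to Grenier \cite{Gre}, for the semiclassical Schr\"odinger equation. The point specific to \eqref{eq:SM} is that both constraints can be used to put the curvature terms into the symmetric form $B$. This requires no symmetry of the map, which is why we can treat tori and several singular points.

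\subsection{Related results}\leavevmode

\smallskip\noindent\textbf{Smooth imploding profiles.}
Smooth radial implosions for the compressible Euler equations were constructed in \cite{MRRS2,BCG}, and relativistic ones in \cite{SWZ1,BC}. Our profiles are closer to the classical family for Burgers' equation, whose exponents are also selected by smoothness at the origin \cite{EF,CGM}.

\smallskip\noindent\textbf{Defocusing equations.}
Blowup has recently been proved for defocusing Schr\"odinger equations in dimensions three, four and five \cite{BCGS}, for an open set of data on the twelve-dimensional torus \cite{OAI}, and for real defocusing wave equations \cite{CIP,SWZ3}. These results concern power nonlinearities, and we do not use them.

\smallskip\noindent\textbf{Negatively curved targets.}
For wave maps, self-similar blowup with suitably chosen negatively curved targets in high dimensions was obtained in \cite{CST,DG}.

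\section{Autonomous ODE for the profile}\label{sec:ODE}

In this section we classify the smooth profiles and introduce coordinates in which they are explicit. From now on,
\[
N=d+2 .
\]

\subsection{Smooth profiles and constraints on the parameters}

Drop $\cL\alpha$ from \eqref{eq:rad}, insert \eqref{eq:ansatz}, and take the sum and difference of the two equations. The Riemann invariants $Z_\pm=W\pm P$ satisfy
\begin{equation}\label{eq:ODE}
(\beta-2W\mp P)\,\Lambda Z_\pm=(2W\pm dP-1)\,Z_\pm,\qquad \Lambda=\xi\pa_\xi .
\end{equation}
This system is autonomous in $\log\xi$. It is regular away from the sonic lines $\beta=2W\pm P$.

\begin{prop}\label{prop:profile}
Let $d\ge2$ and $\frac1N<\beta<1$. The system \eqref{eq:ODE} has a nonconstant solution that is smooth as a radial function on $\R^d$ if and only if $\beta=\beta_j$ for some $j\ge1$. Up to a dilation and the sign of $P$, this solution is $P=W=F$, where $0<F\le\frac1N$ and
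\begin{equation}\label{eq:F}
1-NF=\xi^{2j}(NF)^{2j\beta}.
\end{equation}
\end{prop}

\begin{proof}
The right sides of \eqref{eq:ODE} vanish at $\xi=0$. Hence $(P,W)(0)$ is $(0,0)$, $(0,\frac12)$ or $(\pm\frac1N,\frac1N)$. The first two points lie off the sonic lines. The eigenvalues of the linearization are $-\frac1\beta,-\frac1\beta$ at the first, and $\frac1{\beta-1},\frac d{2(\beta-1)}$ at the second. Both points are sinks, so an orbit that tends to one of them as $\log\xi\to-\infty$ is constant.

After changing the sign of $P$, we may assume $P(0)=W(0)=\frac1N$. Near $\xi=0$ we have $\Lambda Z_-=gZ_-$ with $g(0)=-\frac{2d}{N\beta-1}<0$. Thus $|Z_-|$ is nonincreasing there. Since $Z_-(0)=0$, it vanishes near $0$. Let $[0,\xi_*)$ be the maximal interval on which $Z_-=0$. On this interval, $F=P=W$ solves
\begin{equation}\label{eq:scalar}
(\beta-3F)\Lambda F=F(NF-1).
\end{equation}

If $\beta<\frac3N$, the point $\frac1N$ is a sink of \eqref{eq:scalar}, so $F\equiv\frac1N$. If $\beta=\frac3N$, the equation reads $(NF-1)(3\Lambda F+NF)=0$. The second factor equals $1$ at $\xi=0$ and for as long as $F=\frac1N$, so again $F\equiv\frac1N$. If $\beta>\frac3N$, the value $F=\beta/3$ is incompatible with \eqref{eq:scalar}. Hence $F<\beta/3$, and separation of variables gives
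\begin{equation}\label{eq:kappa}
1-NF=c\,\xi^\kappa(NF)^{\kappa\beta},\qquad \kappa=\Big(\beta-\frac3N\Big)^{-1},
\end{equation}
for a constant $c$.

In all cases $F\le\max(\frac1N,\frac\beta3)<\beta$. So the coefficient $\beta-F$ of $\Lambda Z_-$ stays away from zero, and uniqueness for the linear equation satisfied by $Z_-$ gives $\xi_*=\infty$. A nonconstant solution therefore has $\beta>\frac3N$ and $c\neq0$. If $c<0$, then $F$ increases and reaches $\beta/3$ at a finite value of $\xi$, which is impossible. Thus $c>0$, and we normalize $c=1$. By \eqref{eq:kappa}, $1-NF\sim\xi^\kappa$ near the origin, so smoothness forces $\kappa=2j$. Conversely, for $\kappa=2j$ the implicit function theorem shows that \eqref{eq:F} defines a smooth function of $\xi^{2j}\in[0,\infty)$.
\end{proof}

The exponents $\beta_j$ decrease to $\frac3N$ as $\kappa=2j\to\infty$. Together with \eqref{eq:delta}, this gives the constraint $\frac3N<\frac12$, that is, $d\ge5$. The relation $P=W$ has a geometric meaning. To leading order, the curves $r\mapsto u(t,r)$ have unit geodesic curvature, so they follow horocycles.

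\subsection{Renormalization}

For the rest of this section and in Section \ref{sec:series}, we fix $d\ge5$ and $j>\frac{d+2}{d-4}$, and we write $\beta=\beta_j$ and $\varrho=\varrho_j$. The function $\varrho$ is smooth on
\[
\Omega=\big([0,\infty)\times\R^d\big)\setminus\{(0,0)\},
\]
and it is homogeneous of degree one under $(t,x)\mapsto(\lambda t,\lambda^\beta x)$. Let $z=r^2\varrho^{-2\beta}\in[0,1]$. By \eqref{eq:rho},
\begin{equation}\label{eq:coord}
t=\varrho\,(1-z^j),\qquad r^2=\varrho^{2\beta}z .
\end{equation}
The axis is $z=0$ and the singular time is $z=1$. Since $2j\beta-1=6j/N$, the Jacobian of \eqref{eq:coord} is $\varrho^{2\beta}\mu$, where $\mu=1+\frac{6j}Nz^j$. We obtain
\begin{equation}\label{eq:fields}
\pa_t=\frac1{\varrho\mu}\big(\varrho\pa_\varrho-2\beta z\pa_z\big),\qquad
\Lambda=\frac{2z}\mu\big(jz^{j-1}\varrho\pa_\varrho+(1-z^j)\pa_z\big).
\end{equation}
In these coordinates the profile \eqref{eq:F} is $F=(1-z^j)/N$, and the leading order solution is
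\begin{equation}\label{eq:h}
\alpha=\omega=h,\qquad h=\frac1{N\varrho}.
\end{equation}
Indeed, \eqref{eq:fields} gives $\pa_t\varrho+\frac3N\varrho^{-1}\Lambda\varrho=1$, which is the equation $\pa_th+h(3\Lambda+N)h=0$.

The three characteristic fields of the radial system at \eqref{eq:h} are $\pa_t+c\,h\Lambda$ with $c=1,2,3$. By \eqref{eq:fields},
\begin{equation}\label{eq:char}
\pa_t+c\,h\Lambda=\frac1{\varrho\mu}\Big[\Big(1+\frac{2jc}Nz^j\Big)\varrho\pa_\varrho-e_c(z)\,z\pa_z\Big],\qquad
e_c=2\beta-\frac{2c}N(1-z^j)\ge\frac1j .
\end{equation}
Hence $z=0$ is the only singular point of the linearized profile equations.

\subsection{Outline of the proof}

In Section \ref{sec:series}, we correct \eqref{eq:h} by a series in powers of $\varrho^\delta$ and obtain a compactly supported field whose error vanishes to infinite order at $t=0$. In Section \ref{sec:exact}, we use the symmetric structure of \eqref{eq:sys} to find an exact solution nearby. In Section \ref{sec:proof}, we recover the map and prove Theorem \ref{thm:main}. Appendix \ref{app:gauge} contains the computations for the gauge and the constraints.

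\section{Series near the singular point}\label{sec:series}

Identify $U=(a,w)$ with $(\Re a,\Im a,w)\in\R^{3d}$. We have $B(p,q)=B^l(p)\pa_lq$, with the symmetric matrices
\[
B^l(p)_{km}=p_k\delta_{lm}+p_m\delta_{lk}-p_l\delta_{km}.
\]
Thus \eqref{eq:sys} takes the form $\cR(U)=0$, where
\begin{equation}\label{eq:R}
\cR(U)=\pa_tU+\bA^l(U)\pa_lU-\cD U,\qquad
\bA^l(U)=\begin{pmatrix}2w_lI&0&B^l(\Re a)\\0&2w_lI&B^l(\Im a)\\B^l(\Re a)&B^l(\Im a)&2w_lI\end{pmatrix},
\end{equation}
and $\cD U=(i\Delta a,0)$. The matrices $\bA^l(U)$ are symmetric and linear in $U$. The operator $\cD$ is skew-adjoint and has constant coefficients.

Let $S^m$ be the space of smooth functions $f$ on $\Omega$ such that, for all $n$ and $\gamma$,
\[
|\pa_t^n\pa_x^\gamma f|\lesssim\varrho^{m-n-\beta|\gamma|}\qquad\text{on bounded subsets of }\Omega .
\]
Then $S^mS^{m'}\subset S^{m+m'}$, and $\pa_t$ and $\pa_x$ lower the order by $1$ and $\beta$. The intersection $S^\infty=\bigcap_mS^m$ consists of the smooth functions on $[0,\infty)\times\R^d$ that vanish to infinite order at $(0,0)$. Let $U_0=(hx,hx)\in S^{\beta-1}$. The goal of this section is the following result.

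\begin{prop}\label{prop:app}
For every $\varepsilon>0$ there is a smooth radial field $U_\app$ on $\Omega$, supported in $|x|\le\varepsilon$, such that
\begin{enumerate}
\item $U_\app-U_0\in S^{-1/2}$;
\item $\cR(U_\app)$ is smooth on $[0,\infty)\times\R^d$ and vanishes to infinite order on $\{t=0\}$.
\end{enumerate}
\end{prop}

\subsection{Transport equations}

Let $\cH^m$ be the space of finite sums of functions $\varrho^m(\log\varrho)^lf(z)$, with $l\ge0$ an integer and $f\in C^\infty([0,1];\R)$. These functions are smooth on $\Omega$. By homogeneity, $\cH^m\subset S^{m'}$ for every $m'<m$. By \eqref{eq:coord} and \eqref{eq:fields},
\begin{equation}\label{eq:mapping}
\cH^m\cH^{m'}\subset\cH^{m+m'},\qquad \Lambda\cH^m\subset\cH^m,\qquad \cL\cH^m\subset\cH^{m-2\beta}.
\end{equation}
The last inclusion uses the factor $z$ in the formula for $\Lambda$, which cancels the one in $r^2$.

\begin{lem}\label{lem:transport}
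Let $c\in\{1,2,3\}$, $\phi\in C^\infty([0,1];\R)$, $m\in\R$ and $g\in\cH^{m-1}$. There is $f\in\cH^m$ with
\[
\big(\pa_t+c\,h\Lambda+\varrho^{-1}\phi(z)\big)f=g .
\]
\end{lem}

\begin{proof}
Put $s=\log\varrho$ and $f=\varrho^m\tilde f(s,z)$. We use \eqref{eq:char} and divide by $e_c>0$. The equation becomes
\begin{equation}\label{eq:fuchs}
z\pa_z\tilde f-\nu(z)\tilde f-\lambda(z)\pa_s\tilde f=G .
\end{equation}
Here $\nu$ and $\lambda$ are smooth on $[0,1]$, $\lambda>0$, and $G$ is a polynomial in $s$ with coefficients in $C^\infty([0,1])$. We seek $\tilde f$ of the same kind.

Suppose that $G=z^nG_n(s)+O(z^{n+1})$ for some $n\ge0$. Since $\lambda(0)\ne0$, the operator $n-\nu(0)-\lambda(0)\pa_s$ is surjective on polynomials in $s$, even when $n=\nu(0)$. Let $p(s)$ be a preimage of $G_n$. Subtracting $z^np(s)$ from $\tilde f$ replaces $G$ by a function that is $O(z^{n+1})$. After finitely many steps, we may assume $G=z^n\hat G$ with $n>\nu(0)$.

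Now write $\tilde f=z^n\sum_ls^lf_l(z)$ and $\hat G=\sum_ls^l\hat G_l(z)$, where both sums have the same finite range. Then \eqref{eq:fuchs} reads
\[
zf_l'+(n-\nu)f_l=\hat G_l+(l+1)\lambda f_{l+1}=:g_l .
\]
We solve these equations in decreasing order of $l$ by
\[
f_l(z)=\frac1{I(z)}\int_0^1\sigma^{n-\nu(0)-1}(Ig_l)(\sigma z)\,d\sigma,\qquad
I(z)=\exp\int_0^z\frac{\nu(0)-\nu(y)}y\,dy .
\]
Each $f_l$ is smooth on $[0,1]$.
\end{proof}

\subsection{Recursive formula}

For $\su=(\alpha,\omega)$ and $\su'=(\alpha',\omega')$, define the real bilinear form
\[
\cQ(\su,\su')=\Big(2\omega(\Lambda+1)\alpha'+\alpha(\Lambda+d)\omega',\ \ 2\omega(\Lambda+1)\omega'+\Re\big(\bar\alpha(\Lambda+d)\alpha'\big)\Big).
\]
Then \eqref{eq:rad} is $\pa_t\su+\cQ(\su,\su)=(i\cL\alpha,0)$, and $\su_0=(h,h)$ solves $\pa_t\su_0+\cQ(\su_0,\su_0)=0$.

\begin{lem}\label{lem:formal}
There are pairs $\su_k=(\alpha_k,\omega_k)$, $k\ge1$, with $\Re\alpha_k,\Im\alpha_k,\omega_k\in\cH^{-1+k\delta}$, such that
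\begin{equation}\label{eq:recur}
\pa_t\su_k+\cQ(\su_0,\su_k)+\cQ(\su_k,\su_0)=(i\cL\alpha_{k-1},0)-\sum_{l=1}^{k-1}\cQ(\su_l,\su_{k-l}).
\end{equation}
\end{lem}

\begin{proof}
We argue by induction on $k$. Denote the right side of \eqref{eq:recur} by $(g_1+ig_2,g_3)$. Since $-2\beta=\delta-1$, \eqref{eq:mapping} shows that $g_1,g_2,g_3\in\cH^{-2+k\delta}$. Let $y=\Re\alpha_k-\omega_k$ and $q=\Im\alpha_k$. Then \eqref{eq:recur} is equivalent to the triangular system
\begin{align*}
\pa_ty+h\Lambda y+(2-d)h\,y&=g_1-g_3,\\
\pa_tq+2h\Lambda q+(Nh+\Lambda h)\,q&=g_2,\\
\pa_t\omega_k+3h\Lambda\omega_k+(2Nh+3\Lambda h)\,\omega_k&=g_3-h(\Lambda+d)y-y(\Lambda+d)h .
\end{align*}
Both $h$ and $\Lambda h$ have the form $\varrho^{-1}\phi(z)$. So Lemma \ref{lem:transport} solves the three equations in turn.
\end{proof}

\subsection{Proof of Proposition \ref{prop:app}}

Let $\chi$ be a smooth function on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

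\smallskip\noindent\textbf{Summation at the singular point.}
Let $U_k=(\alpha_kx,\omega_kx)$ and $m_k=\beta-1+(k-\frac12)\delta$. For $k\ge1$ we have $U_k\in S^{m_k+\delta/4}$. The functions $\chi(\varrho/\varepsilon')$ are bounded in $S^0$, uniformly in $\varepsilon'$. Hence $\chi(\varrho/\varepsilon')U_k\to0$ in $S^{m_k}$ as $\varepsilon'\to0$. Take $\varepsilon_0=\varepsilon^{1/\beta}$. For $k\ge1$, choose $\varepsilon_k\le2^{-k}\varepsilon_0$ so small that the $S^{m_k}$ seminorms of $\chi(\varrho/\varepsilon_k)U_k$ involving at most $k$ derivatives are at most $2^{-k}$. Then
\[
\tilde U=\sum_{k\ge0}\chi(\varrho/\varepsilon_k)\,U_k
\]
is radial, and it is supported in $|x|\le\varepsilon$ because $r\le\varrho^\beta$. Since $(1-\chi(\varrho/\varepsilon_k))U_k\in S^\infty$, we have
\begin{equation}\label{eq:sum}
\tilde U-U^{[K]}\in S^{m_K}\quad\text{for all }K\ge1,\qquad U^{[K]}=\sum_{k<K}U_k .
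\end{equation}

By \eqref{eq:recur}, the terms of $\cR(U^{[K]})$ that lie in $x\,\cH^{-2+k\delta}$ with $k<K$ cancel. So $\cR(U^{[K]})\in S^{m_K-1}$. The fields $\tilde U$ and $U^{[K]}$ lie in $S^{\beta-1}$, and $\cD$ lowers the order by $2\beta<1$. Therefore \eqref{eq:R} and \eqref{eq:sum} give $\cR(\tilde U)-\cR(U^{[K]})\in S^{m_K-1}$. As $K$ is arbitrary, $\cR(\tilde U)\in S^\infty$.

\smallskip\noindent\textbf{Summation at the singular time.}
It remains to remove the Taylor series of the error along $\{t=0\}$. We first note that
\begin{equation}\label{eq:ideal}
\cR(\tilde U+Z)\in S^\infty\qquad\text{whenever }Z\in S^\infty,
\end{equation}
because $S^\infty$ is stable under differentiation and under multiplication by elements of any $S^m$. Starting from $Z_0=0$, define
\[
G_n(x)=\frac1{n!}\,\pa_t^n\cR(\tilde U+Z_n)(0,x),\qquad Z_{n+1}=Z_n-\frac{t^{n+1}}{n+1}\,G_n .
\]
By induction and \eqref{eq:ideal}, each $G_n$ is a smooth radial field, supported in $|x|\le\varepsilon$ and vanishing to infinite order at $x=0$, and each $Z_n$ lies in $S^\infty$. For fixed $x\ne0$ the field $\tilde U$ is smooth near $(0,x)$, so
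\[
\cR(\tilde U+Z_{n+1})=\cR(\tilde U+Z_n)-t^nG_n+O(t^{n+1}).
\]
By induction, $\cR(\tilde U+Z_n)=O(t^n)$ at each such $x$.

If $t_n\to0$ fast enough, Borel's lemma shows that
\[
Z=-\sum_{n\ge0}\chi(t/t_n)\frac{t^{n+1}}{n+1}\,G_n
\]
is smooth on $[0,\infty)\times\R^d$, with $Z-Z_n=O(t^{n+1})$ for every $n$. All derivatives of $Z$ vanish at $(0,0)$, so $Z\in S^\infty$. Let $U_\app=\tilde U+Z$. By \eqref{eq:ideal}, $\cR(U_\app)$ is smooth up to $t=0$. It vanishes to infinite order at $(0,x)$ for $x\ne0$, and by continuity also for $x=0$. This proves (2). Since $m_1=-\frac12$, (1) follows from \eqref{eq:sum}. \qed

\section{Exact solutions issuing from the singular time}\label{sec:exact}

Let $M$, $x_i$ and $j_i$ be as in Theorem \ref{thm:main}. Choose $\varepsilon>0$ so that the closed balls $\bar B(x_i,\varepsilon)$ are embedded and pairwise disjoint. For each $i$, apply Proposition \ref{prop:app} with $j=j_i$ and center the resulting field at $x_i$. From now on, $U_\app$ denotes the sum of these fields.

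The summands are radial and have disjoint supports. Hence $U_\app$ satisfies the constraints \eqref{eq:constr} exactly, and the errors of the summands add. Each summand lies in $S^{\beta-1}$ for its own $\beta<1$, and $\varrho\ge t$. So for $0<t\le1$ and all $s,n,K$,
\begin{equation}\label{eq:bounds}
\|\pa_x^\gamma U_\app\|_{L^\infty}\le C_\gamma t^{-|\gamma|}\quad(|\gamma|\ge1),\qquad
\|\pa_t^n\cR(U_\app)\|_{H^s}\le C_{s,n,K}\,t^K .
\end{equation}
Moreover, $U_\app$ and each of its spacetime derivatives are bounded by a negative power of $t$.

\begin{prop}\label{prop:exact}
There are $t_0>0$ and a solution $U=U_\app+V\in C^\infty((0,t_0];H^\infty)$ of \eqref{eq:sys} and \eqref{eq:constr} such that, for all $s,n,K$,
\begin{equation}\label{eq:flat}
\|\pa_t^nV(t)\|_{H^s}\le C_{s,n,K}\,t^K .
\end{equation}
\end{prop}

We use two lemmas. The first is the classical local theory for symmetric hyperbolic systems \cite[Chapter 2]{Maj}. As observed in \cite{Gre}, a skew-adjoint term with constant coefficients does not affect it, since such a term drops out of every energy estimate.

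\begin{lem}\label{lem:LWP}
Data in $H^\infty$ at a time $\tau$ determine a unique maximal solution $U\in C^\infty([\tau,\tau^*);H^\infty)$ of $\cR(U)=0$. If $\tau^*<\infty$, then $\|U(t)\|_{H^s}$ is unbounded as $t\to\tau^*$ for every integer $s>\frac d2+1$.
\end{lem}

The second lemma is proved in Appendix \ref{app:gauge}.

\begin{lem}\label{lem:constr}
Let $U\in C^\infty(I;H^\infty)$ solve \eqref{eq:sys} on an interval $I$, and suppose that \eqref{eq:constr} holds at one time. Then \eqref{eq:constr} holds at all times, and the forms \eqref{eq:forms} satisfy \eqref{eq:struct} on $I\times M$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
For small $\tau>0$, let $U^\tau$ be the solution with $U^\tau(\tau)=U_\app(\tau)$. By Lemma \ref{lem:constr}, it satisfies \eqref{eq:constr}. The difference $V=U^\tau-U_\app$ solves
\begin{equation}\label{eq:V}
\pa_tV+\bA^l(U_\app+V)\pa_lV+\bA^l(V)\pa_lU_\app=\cD V-\cR(U_\app),\qquad V(\tau)=0 .
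\end{equation}

\smallskip\noindent\textbf{Energy estimate.}
For an integer $s\ge0$ and $t\le1$, let
\[
\|V\|_s^2=\sum_{|\gamma|\le s}t^{2|\gamma|}\|\pa^\gamma V\|_{L^2}^2 .
\]
Apply $\pa^\gamma$ to \eqref{eq:V} and pair with $t^{2|\gamma|}\pa^\gamma V$. The term $\cD V$ contributes nothing. Since $\bA^l$ is symmetric and linear, an integration by parts bounds the principal term by
\[
C\big(\|\nabla U_\app\|_{L^\infty}+\|\nabla V\|_{L^\infty}\big)\|V\|_s^2 .
\]
By the Leibniz rule and \eqref{eq:bounds},
\[
t^{|\gamma|}\big\|[\pa^\gamma,\bA^l(U_\app)]\pa_lV\big\|_{L^2}
+t^{|\gamma|}\big\|\pa^\gamma\big(\bA^l(V)\pa_lU_\app\big)\big\|_{L^2}\le C_st^{-1}\|V\|_s .
\]
By the Gagliardo--Nirenberg inequality,
\[
t^{|\gamma|}\big\|[\pa^\gamma,\bA^l(V)]\pa_lV\big\|_{L^2}\le C_s\|\nabla V\|_{L^\infty}\|V\|_s .
\]
The derivative of the weights contributes at most $Cst^{-1}\|V\|_s^2$. Therefore, for as long as
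\begin{equation}\label{eq:boot}
\|\nabla V(t)\|_{L^\infty}\le t^{-1},
\end{equation}
we have for every $K$
\[
\frac d{dt}\|V\|_s\le\frac{C_s}t\|V\|_s+C_{s,K}t^K ,
\]
where $C_s$ depends on neither $K$ nor $\tau$. For $K\ge C_s$, integration from $\tau$ gives
\begin{equation}\label{eq:gronwall}
\|V(t)\|_s\le C_{s,K}\,t^{C_s}\int_\tau^t\sigma^{K-C_s}\,d\sigma\le C_{s,K}\,t^{K+1}.
\end{equation}

\smallskip\noindent\textbf{Bootstrap.}
Fix an integer $s_0>\frac d2+1$ and $K\ge\max(C_{s_0},s_0)$. By Sobolev embedding and \eqref{eq:gronwall},
\[
\|\nabla V\|_{L^\infty}\le Ct^{-s_0}\|V\|_{s_0}\le C_* ,
\]
with $C_*$ independent of $\tau$. Let $t_0=\min(1,\frac1{2C_*})$. For $t\le t_0$, this bound is strictly stronger than \eqref{eq:boot}. By continuity and Lemma \ref{lem:LWP}, $U^\tau$ exists on $[\tau,t_0]$ for each $\tau<t_0$, and \eqref{eq:gronwall} holds there for every $s$ and all large $K$. This is \eqref{eq:flat} for $n=0$, uniformly in $\tau$. The cases $n\ge1$ follow inductively from \eqref{eq:V}.

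\smallskip\noindent\textbf{Passage to the limit.}
By the Arzel\`a--Ascoli theorem, there is a sequence $\tau\to0$ along which $U^\tau$ converges in $C^\infty_{\mathrm{loc}}((0,t_0]\times M)$. The limit solves \eqref{eq:sys} and \eqref{eq:constr}. By Fatou's lemma it satisfies \eqref{eq:flat}, so it lies in $C^\infty((0,t_0];H^\infty)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $U=(a,w)$ be the solution of Proposition \ref{prop:exact}. If $M$ is a torus, we lift $U$ to a periodic field on $\R^d$. Define $\theta$, $\cA$ and $\Theta$ by \eqref{eq:forms} and \eqref{eq:frame}.

\smallskip\noindent\textbf{Construction of the map.}
By Lemma \ref{lem:constr}, the integrability conditions \eqref{eq:struct} hold on the simply connected set $(0,t_0]\times\R^d$. Hence \eqref{eq:frame} has a smooth solution $\bF=(u,e_1,e_2)$ with values in $SO^+(1,2)$, unique up to a constant left factor. Thus $u$ takes values in $\HH^2$, and we orient $\HH^2$ so that $Je_1=e_2$. Identify $T_u\HH^2$ with $\C$ by means of the frame. Then $\pa_ku=a_k$, $\pa_tu=b$, $\nabla_k=D_k$ and $J=i$. So the relation $b=iD_ka_k$ is \eqref{eq:SM}.

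By \eqref{eq:flat}, $V$ extends smoothly to $t=0$, where it vanishes. Hence $\Theta$ is smooth up to $t=0$ away from the points $x_i$ and their lifts. Integrating \eqref{eq:frame} in $t$ shows that the same is true of $\bF$.

\smallskip\noindent\textbf{Periodicity and decay.}
Let $\mathcal O\subset\R^d$ be the complement of the balls $\bar B(x_i,\varepsilon)$ and of their lifts. This set is connected. On $\mathcal O$ we have $U=V$, so the spatial components of $\Theta$ vanish there at $t=0$. Therefore $\bF(0,\cdot)$ is constant on $\mathcal O$. Let $Q$ be the value of $u(0,\cdot)$ on $\mathcal O$.

Suppose that $M$ is a torus, and let $\ell$ be a period. By uniqueness, $\bF(t,x+\ell)=g_\ell\bF(t,x)$ for a constant matrix $g_\ell$. Taking $x\in\mathcal O$ and $t\to0$ gives $g_\ell=I$. So $u$ descends to $M$.

Suppose that $M=\R^d$. By \eqref{eq:flat}, the time component of $\Theta$ is bounded in $L^2(\mathcal O)\cap L^\infty(\mathcal O)$, uniformly for $0<t\le t_0$. Integrating \eqref{eq:frame} from $t=0$, we find that $\bF$ is bounded on $[0,t_0]\times\mathcal O$, and that $u(t)-Q$ is bounded in $L^2(\mathcal O)$. The complement of $\mathcal O$ is compact, so $\bF$ is bounded on $[\tau,t_0]\times\R^d$ for each $\tau>0$. By \eqref{eq:frame}, every derivative of $\bF$ equals $\bF$ times a polynomial in $U$ and its derivatives, with no constant term. It follows that $u-Q\in C^\infty((0,t_0];H^\infty)$.

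\smallskip\noindent\textbf{Asymptotics.}
On $\bar B(x_i,\varepsilon)$, Proposition \ref{prop:app}(1) and \eqref{eq:flat} give
\[
\Big|a-\frac{x-x_i}{N\varrho}\Big|\le C\varrho^{-1/2},\qquad \varrho=\varrho_{j_i}(t,x-x_i).
\]
Recall that $|\nabla u|=|a|$. Set $T=t_0$, and replace $u(t,x)$ by $\iota(u(T-t,x))$, where $\iota$ is a reflection of $\HH^2$ fixing $Q$. The new map solves \eqref{eq:SM} on $[0,T)$, and it satisfies (1) and \eqref{eq:asym}.

By \eqref{eq:coord}, the main term in \eqref{eq:asym} is $N^{-1}z^{1/2}\varrho^{\beta-1}$. Since $\varrho\ge T-t$ and $\beta<\frac12$, this term and the error are both $O((T-t)^{\beta-1})$. Where $z=\frac12$ we have $\varrho\asymp T-t$, and the main term dominates as $t\to T$. At $t=T$ we have $z=1$ and $\varrho=|x-x_i|^{1/\beta}$. This proves \eqref{eq:rate} and completes the proof of Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:targets}]
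Let $\pi:\HH^2\to\Sigma$ be nonconstant, holomorphic and totally geodesic. Its differential is parallel and commutes with the complex structures. Hence $\pi\circ u$ is a Schr\"odinger map, and $|\nabla(\pi\circ u)|=c|\nabla u|$ for a constant $c>0$. It is null-homotopic because $\HH^2$ is contractible. On $\R^d$, rescaling gives any positive value of the energy.
\end{proof}

\appendix

\section{Derivations for the gauge system}\label{app:gauge}

Here we relate \eqref{eq:sys} to \eqref{eq:struct} and prove Lemma \ref{lem:constr}. For smooth $(a,w)$, define $\theta$ and $\cA$ by \eqref{eq:forms}, and let
\[
X=d\theta+i\cA\wedge\theta,\qquad Y=d\cA-\theta^1\wedge\theta^2 .
\]
The spatial components $X_{kl}$, $Y_{kl}$ of these two-forms are the expressions in \eqref{eq:constr}. We write $D_0=\pa_t-i|w|^2$ and $F_{kl}=\pa_kw_l-\pa_lw_k$.

\subsection{Time components}

We claim that \eqref{eq:sys} is equivalent to
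\begin{equation}\label{eq:time}
X_{0k}=iD_lX_{lk},\qquad Y_{0k}=2w_lY_{kl}-\Re(\bar a_lX_{kl}).
\end{equation}
In particular, \eqref{eq:struct} is equivalent to \eqref{eq:sys} together with \eqref{eq:constr}.

We have $B(a,w)_k=a_k\dv w+F_{kl}a_l$. So the first equation of \eqref{eq:sys} can be written as
\[
D_0a_k=iD_lD_la_k-F_{kl}a_l .
\]
Since $[D_k,D_l]=iF_{kl}$, we also have $D_kb=iD_lD_ka_l-F_{kl}a_l$. As $X_{0k}=D_0a_k-D_kb$, this equation is equivalent to the first identity in \eqref{eq:time}.

Next, $b=i\dv a-w_la_l$ gives
\[
Y_{0k}=\pa_tw_k+2w_l\pa_kw_l-\Im(\bar ba_k)
=\pa_tw_k+2w_l\pa_kw_l+\Re(\bar a_k\dv a)-w_l\Im(\bar a_ka_l).
\]
From $\pa_ka_l-\pa_la_k=X_{kl}-i(w_ka_l-w_la_k)$ we get
\[
\Re B(\bar a,a)_k=\Re(\bar a_k\dv a)+\Re(\bar a_lX_{kl})+w_l\Im(\bar a_ka_l).
\]
Subtracting, we find
\[
Y_{0k}-\big(\pa_tw+2w\cdot\nabla w+\Re B(\bar a,a)\big)_k=2w_lY_{kl}-\Re(\bar a_lX_{kl}).
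\]
This proves the claim.

\subsection{Proof of Lemma \ref{lem:constr}}

Differentiating the definitions of $X$ and $Y$ gives the Bianchi identities
\begin{equation}\label{eq:bianchi}
dX+i\cA\wedge X=iY\wedge\theta,\qquad dY=\Im(\bar\theta\wedge X).
\end{equation}
We work on a compact subinterval of $I$. Let $\eta^2=\sum_{k,l}(|X_{kl}|^2+Y_{kl}^2)$ and $\mathcal N(t)=\int_M\eta^2\,dx$. The symbol $\approx$ will mean equality up to a pointwise error $O(\eta)$. By \eqref{eq:time}, $Y_{0k}\approx0$.

The $(0,k,l)$ component of the first identity in \eqref{eq:bianchi}, together with \eqref{eq:time}, gives
\[
\pa_tX_{kl}\approx iD_kD_mX_{ml}-iD_lD_mX_{mk}.
\]
Multiply by $\bar X_{kl}$, sum and integrate. The right side contributes $-2i\sum_l\|D_mX_{ml}\|_{L^2}^2$, which is purely imaginary. Hence
\begin{equation}\label{eq:Xest}
\frac d{dt}\int\sum_{k,l}|X_{kl}|^2=O(\mathcal N).
\end{equation}

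The $(0,k,l)$ component of the second identity gives $\pa_tY_{kl}\approx G_{kl}-G_{lk}$, where
\[
G_{kl}=\pa_kY_{0l}-\Im(\bar a_kX_{0l})
\approx2w_m\pa_kY_{lm}-\Re(\bar a_m\pa_kX_{lm})-\Re(\bar a_k\pa_mX_{ml}).
\]
The spatial components of \eqref{eq:bianchi} show that $\pa_kZ_{lm}+\pa_lZ_{mk}+\pa_mZ_{kl}\approx0$ for $Z\in\{X,Y\}$. Consequently, for $Z,Z'\in\{X,Y\}$,
\begin{equation}\label{eq:cyc}
Z'_{kl}\pa_kZ_{lm}=-\tfrac12Z'_{kl}\pa_mZ_{kl}+O(\eta^2).
\end{equation}
We pair the three terms of $G_{kl}$ with $Y_{kl}$ and apply \eqref{eq:cyc}, after an integration by parts in the third. Up to $O(\mathcal N)$, the results are
\[
-\int w_mY_{kl}\pa_mY_{kl},\qquad
\frac12\Re\int\bar a_mY_{kl}\pa_mX_{kl},\qquad
\frac12\Re\int\bar a_mX_{kl}\pa_mY_{kl}.
\]
Their sum is
\[
\frac12\int\Big(-w_m\pa_m(Y_{kl}Y_{kl})+\Re\big(\bar a_m\pa_m(X_{kl}Y_{kl})\big)\Big)=O(\mathcal N),
\]
by one more integration by parts. With \eqref{eq:Xest}, this gives $|\mathcal N'|\le C\mathcal N$. Since $\mathcal N$ vanishes at one time, it vanishes identically. By \eqref{eq:time}, the time components of $X$ and $Y$ vanish as well. \qed

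\end{document}
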